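\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\re}{Re}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wick}[1]{{:}\,#1\,{:}}

\title{Bogoliubov and Logarithmic Corrections for the Bose Gas in the Gross--Pitaevskii Limit at Positive Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ bosons on the unit torus in the Gross--Pitaevskii limit, for repulsive interactions of finite range that may have a hard core. We prove the conjectured second order expansion of the canonical free energy, at all temperatures up to a fixed multiple of the critical one. The remainder is at most $N^{1/3}$ times a power of $\ln N$. In the condensed phase, at temperatures $T\sim N^{2/3}$, we also identify the next term. It equals $-\frac83a^2N_0T^2\ln N$, where $a$ is the scattering length and $N_0$ the condensate occupation of the ideal gas, so the exponent $1/3$ is optimal. Finally, we determine in trace norm the leading correction to the one-particle density matrix.
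\end{abstract}

\section{Introduction and main results}

\subsection{Background and summary}

The low-lying spectrum of a Bose gas in the Gross--Pitaevskii (GP) limit is described by Bogoliubov theory \cite{BBCS}. In the thermodynamic limit, the Lee--Huang--Yang correction is known to give a lower bound for the ground state energy \cite{FS}, and for the free energy at temperatures far below the critical one \cite{HHNST,FGJMOT}. A proof of Bose--Einstein condensation in that limit at sufficiently low temperatures has recently been announced \cite{OAI}.

Less is known at temperatures comparable to the critical one, where a positive fraction of the particles is excited. The first order effect of the interaction was established by Seiringer \cite{Sei} and Yin \cite{Yin} in the thermodynamic limit, and by Deuchert and Seiringer \cite{DS} in the GP limit. In \cite{DS} the interaction energy, which is of order $N$, is found up to $O(N^{1-\alpha})$ for $\alpha<4/6885$. The one-particle density matrix of the Gibbs state is shown to agree with that of the ideal gas up to $O(N^{1-\sigma})$ for $\sigma<1/6885$.

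The next term in the free energy is of order $N^{2/3}$ and comes from a temperature-dependent Bogoliubov theory \cite{LY,NRS}. It was obtained as an upper bound in the grand canonical ensemble by Boccato, Deuchert and Stocker \cite{BDS}, with remainder $O(N^{7/12})$. Caporaletti and Deuchert \cite{CD} included hard cores, with remainder $O(N^{11/18})$. Both papers conjecture a matching lower bound, as well as the corresponding canonical formula. Brooks, Oldenburg and Saint Aubin \cite{BOS} have proved the analogous upper bound in the thermodynamic limit, and they point out that the following order is believed to contain a logarithm. To our knowledge, a matching lower bound was available only for mean-field interactions, by the work of Deuchert, Nam and Napi\'orkowski \cite{DNN}.

Here we prove the canonical formula in the setting of \cite{DS}, with a remainder of optimal order up to logarithms. We then compute the logarithmic term, as an upper and as a lower bound.

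\subsection{Notation}

We write $x\lesssim y$ for $x\le Cy$, and $x\sim y$ if also $y\lesssim x$. Constants depend only on the potential $v$ and on the number $\delta_0$ introduced below, and $N$ is always large. We put $\ell=\ln N$. The notation $x\prec y$, or $x=O_\prec(y)$, means $|x|\le\ell^Cy$. By $O(N^{-\infty})$ we denote quantities that are $O(N^{-k})$ for every $k$. Quantum and classical relative entropies are written $S(\cdot,\cdot)$ and $\Ent(\cdot|\cdot)$.

For a random variable $X$, we write $X=\cO(y)$ if there is a $C$ such that, for every $k$ and all large $N$,
\[
(\E|X|^q)^{1/q}\le Cq^Cy\qquad\text{for }2\le q\le\ell^k .
\]
We write $X=\tO(y)$ if $X=\cO(\ell^Cy)$. The following facts are used without comment.
\begin{itemize}
\item Such bounds can be added, multiplied, and integrated over a spatial variable.
\item A Gaussian polynomial of bounded degree is $\cO$ of its $L^2$-norm, by hypercontractivity.
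\item If $X=\tO(y)$, then for every $k$ we have $X\prec y$ outside an event of probability $e^{-\ell^k}$.
\item $\cO$-bounds survive a change of measure with bounded density, and $\tO$-bounds survive one with density $\lesssim N$.
\end{itemize}

\subsection{The model}

By scaling, we may work on the unit torus $\Lambda$, with momenta $p\in2\pi\mathbb Z^3$. Let $v:[0,\infty)\to[0,\infty]$ be measurable and supported in $[0,R_0]$, with scattering length $a_v>0$. On $\mathcal H_N=L^2_{\rm sym}(\Lambda^N)$ we consider
\[
H_N=\sum_{i=1}^N-\Delta_i+V,\qquad V=\sum_{i<j}v_N(x_i-x_j),\qquad v_N(x)=N^2v(N|x|),
\]
where $|x|$ is the distance to the origin in $\Lambda$. The scattering length of $v_N$ is $a=a_v/N$. At temperature $T=1/\beta$, the free energy $F=-T\ln\Tr e^{-\beta H_N}$ is the minimum of
\[
\mathcal F(\Gamma)=\Tr H_N\Gamma+T\Tr\Gamma\ln\Gamma
\]
over states on $\mathcal H_N$. The one-particle density matrix (1-pdm) $\gamma$ of $\Gamma$ is normalized to have trace $N$.

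For the \emph{canonical} ideal gas, we denote by $\Gamma_0$, $F_0$, $\gamma_0$ and $N_0$ the Gibbs state, the free energy, the 1-pdm and the expected occupation of the mode $p=0$. Its critical temperature is $T_c=4\pi(N/\zeta(3/2))^{2/3}$. We set
\[
\kappa=16\pi aN_0,\qquad
\mathcal B=-\frac12\sum_{p\ne0}\Big[\frac{\kappa}{p^2}-\ln\Big(1+\frac{\kappa}{p^2}\Big)\Big].
\]

\subsection{The main theorems}

\begin{theorem}\label{thm:F}
Fix $\delta_0\in(0,1/2)$ and define $\mathcal R$ by
\begin{equation}\label{eq:main}
F=F_0+4\pi a\,(2N^2-N_0^2)+T\mathcal B+\mathcal R .
\end{equation}
\begin{enumerate}
\item[(a)] Uniformly for $0<T\le T_c/\delta_0$, we have $|\mathcal R|\le(\ln N)^C(1+\sqrt T)$.
\item[(b)] Uniformly for $\delta_0T_c\le T\le(1-\delta_0)T_c$, we have
\[
\mathcal R=-\frac83\,a^2N_0T^2\ln N+O\big(N^{1/3}(\ln N)^{3/4}\big).
\]
\end{enumerate}
\end{theorem}

To describe the 1-pdm, let $|p\rangle$ be the normalized plane wave, and put
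\[
\gamma^{\rm B}=\gamma_0+\sum_{p\neq0}m_p\big(|0\rangle\langle0|-|p\rangle\langle p|\big),\qquad m_p=\frac{\kappa T}{2p^2(p^2+\kappa)} .
\]

\begin{theorem}\label{thm:pdm}
Let $0<T\le T_c/\delta_0$, let $\Gamma$ be a state with $\mathcal F(\Gamma)\le F+\delta$, and put $\delta'=\delta+1+\sqrt T$. Then
\[
\|\gamma-\gamma^{\rm B}\|_{\rm tr}\le(\ln N)^C\sqrt{N\delta'} .
\]
If $\Gamma$ is translation invariant, the right side can be replaced by $(\ln N)^C(\sqrt{T\delta'}+\delta')$. In particular, the Gibbs state satisfies $\|\gamma-\gamma^{\rm B}\|_{\rm tr}\le(\ln N)^C(1+T^{3/4})$.
\end{theorem}

\subsubsection*{Remarks:}
\begin{enumerate}
\item In the regime of part (b), the four terms of the expansion have the orders $N^{5/3}$, $N$, $N^{2/3}$ and $N^{1/3}\ln N$. Hence only the power of the logarithm in part (a) can be improved there. Part (a) includes the critical point.
\item In the same regime, the Gibbs state satisfies
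\[
\|\gamma-\gamma_0\|_{\rm tr}=2\sum_{p\neq0}m_p+O_\prec(N^{1/2})\sim N^{2/3}.
\]
The optimal value of the exponent $\sigma$ in \cite{DS} is therefore $1/3$.
\item The bound in \cite{DS} for approximate minimizers is of order $N(\delta/N)^{1/8}$ in $\delta$. Our exponent $1/2$ cannot be improved. Indeed, conjugating the Gibbs state with $\prod_je^{it\cos(2\pi x_{j,1})}$ costs $\delta=2\pi^2t^2N$ and rotates the condensate by an angle of order $t$.
\item Logarithms at order $a^2$ were found in the physics literature for the critical temperature \cite{HBL,AMT}. The term in part (b) has the same origin, the mass renormalization of three-dimensional $|\phi|^4$ theory.
\item We do not determine the term of order $N^{1/3}$ in part (b). Nor do we treat the grand canonical ensemble or the thermodynamic limit.
\end{enumerate}

\subsection{The proof strategy}

Both bounds are reduced to the partition function of a weakly coupled classical $|\phi|^4$ field. Section~\ref{sec:fields} introduces this field and contains the Gaussian computations.

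For the upper bound in Section~\ref{sec:upper}, we multiply the ideal Gibbs state by a single Jastrow factor. Such factors, and cancellations between their numerator and denominator, were also used in \cite{CD}. We choose the range to be $\sqrt{6\beta}$. With this choice, the factor produces both the short-range correlations and the thermal Bogoliubov correlations, so no Bogoliubov transformation is needed.

In Section~\ref{sec:lower} we complete a square, in the spirit of \cite{FS,BBCO}, to replace $v_N$ by a contact interaction between low momenta. The operator in this square is truncated in phase space. This makes the three-body remainder harmless, and it serves the same purpose as the local particle number cutoff in the trial state of \cite{BOS}. We then pass to Husimi measures, as in \cite{LNR,DNN}, and estimate the classical problem by a variational argument of the kind used in \cite{BG}. For the logarithmic term, only some of the modes are made classical, as in \cite[Section~3.3]{DS}.

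The resulting lower bound controls a relative entropy, from which Theorem~\ref{thm:pdm} follows in Section~\ref{sec:pdm}.

\section{Classical fields for the ideal gas}\label{sec:fields}

\subsection{Two representations}

Except in Sections~\ref{sec:uniform} and \ref{sec:pdmlow}, we assume $\ell^{k_0}\le T\le T_c/\delta_0$. The constant $k_0$ is fixed last, and no exponent $C$ depends on it. Put
\[
\eps=T^{-1/2},\quad g=4\pi a\beta\sim\frac1{NT},\quad K=\ell^{2/3}\sqrt T,\quad \mathcal P=\{0<|p|\le K\},\quad M=|\mathcal P|+1 .
\]
We often use $T^{3/2}\lesssim N$ and $M\lesssim K^3$. Let $N_c=\sum_{p\ne0}(e^{\beta p^2}-1)^{-1}\lesssim T^{3/2}$. We distinguish two cases.
\begin{itemize}
\item In \emph{Case I}, $N-N_c\ge N^{2/3}\ell^4$, and we set $\mu=0$.
\item In \emph{Case II} this inequality fails. Then $\mu<0$ is the chemical potential at which the grand canonical ideal gas has $N$ particles on average.
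\end{itemize}
Define
\[
\bar n_p=\frac1{e^{\beta(p^2-\mu)}-1},\qquad n=N-\sum_{p\in\mathcal P}\bar n_p>0,\qquad E_*=4\pi a(2N^2-n^2).
\]

A \emph{field} is a function $\phi(x)=\sum_{|p|\le K}\phi_pe^{ipx}$. We write
\[
\phi=e^{i\theta}(z+\psi),\qquad z\ge0,\qquad \textstyle\int\psi=0,\qquad R=\|\phi\|_2^2 .
\]
For $\sigma\in\{0,1\}$, let $\mathbb G_\sigma$ be the law under which the $\psi_p$, $p\in\mathcal P$, are independent circular Gaussians with variances $c_p=\bar n_p+\sigma$. Put $\mathcal C(x)=\sum_{\mathcal P}c_pe^{ipx}$ and $c=\mathcal C(0)$. We have $p^2c_p\le T+\sigma K^2$, and the Hausdorff--Young inequality gives
\begin{equation}\label{eq:cov}
c\lesssim T^{3/2}+\sigma K^3,\quad \|\mathcal C\|_2\lesssim T,\quad \|\mathcal C\|_3\lesssim T\ell^{4/3},\quad \|\mathcal C\|_4^4\lesssim T^{9/2}+\sigma K^9 .
\end{equation}

Let $|\phi\rangle$ be the coherent state of the modes $|p|\le K$, and let $d\phi=\prod_p\pi^{-1}d^2\phi_p$. For a function $\varphi$ of the field, define $\Op(\varphi)=\int\varphi(\phi)|\phi\rangle\langle\phi|\,d\phi$. Then
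\begin{equation}\label{eq:op}
a_p\Op(\varphi)=\Op(\phi_p\varphi)\quad(|p|\le K),\qquad \Op(\varphi)^*\Op(\varphi)\le\Op(|\varphi|^2).
\end{equation}
The Husimi measure $\mathbb Q$ of a state $\Gamma$ is defined by $\E_{\mathbb Q}\varphi=\Tr\Op(\varphi)\Gamma$.

We write $n_p=a_p^*a_p$ and $\mathcal N_>=\sum_{|p|>K}n_p$. Let $\Gamma^<$ be the ideal Gibbs state restricted to $\mathcal N_>=0$. Let $\Gamma^e$ be the $N$-particle Gibbs state of $\sum_pe(p)n_p$, where $e(p)=p^2$ for $|p|\le K$ and $e(p)=K^2/8+p^2/N$ otherwise. The following lemma is proved in the Appendix.

\begin{lemma}\label{lem:ideal}
There is a number $\Theta$, with $\Theta=1+O(N^{-\infty})$ in Case I and $\Theta\lesssim N$ in Case II, such that the following holds.
\begin{enumerate}
\item[(a)] The states $\Gamma_0,\Gamma^<,\Gamma^e$ differ by $O(N^{-\infty})$ in trace norm, and their free energies differ by $O(N^{-\infty})$.
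\item[(b)] In Case I, $N_0=n+O(N^{-\infty})$. In Case II, $T\sim N^{2/3}$, $n+N_0\prec T$ and $\sum_p\Tr n_p^2\Gamma^<\prec T^2$.
\item[(c)] In $\Gamma^e$, the law of $(n_p)_{p\in\mathcal P}$ is at most $\Theta$ times the product of the geometric laws with means $\bar n_p$. Under the Husimi measure $\mathbb P_1$ of $\Gamma^e$, the law of $\psi$ is at most $\Theta\mathbb G_1$. Moreover, $R=N+M+\cO(\sqrt{N+M})$ and $\E e^{tR}\le(1-t)^{-N-M}$ for $0\le t<1$.
\item[(d)] There is a probability measure $\mathbb P_0$ on fields such that $\Gamma^<=\E|u^{\otimes N}\rangle\langle u^{\otimes N}|$ with $u=\phi/\sqrt R$. Under $\mathbb P_0$, the law of $(R,\psi)$ is at most $\Theta\,\frac{R^Ne^{-R}}{N!}dR\otimes\mathbb G_0$.
\end{enumerate}
\end{lemma}

By part (b), Theorem~\ref{thm:F}(a) amounts to $\beta(F-F_0-E_*)=\mathcal B+O_\prec(\eps)$. In Case II we have $\mathcal B\prec\eps$.

\subsection{The quartic functional}

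Let
\[
U(\phi)=\int\big[|\phi|^4-(4c+2n)|\phi|^2+2c^2+2cn+n^2\big].
\]
We use the Wick products $\wick{|\psi|^2}=|\psi|^2-c$, $\wick{|\psi|^2\psi}=(|\psi|^2-2c)\psi$ and $\wick{|\psi|^4}=|\psi|^4-4c|\psi|^2+2c^2$. For every field $h$,
\begin{align}
U(h+\psi)=\int\Big[&(|h|^2-n)^2+4(|h|^2-n)\re\bar h\psi+(4|h|^2-2n)\wick{|\psi|^2}\notag\\
&+2\re\bar h^2\psi^2+4\re\bar h\,\wick{|\psi|^2\psi}+\wick{|\psi|^4}\Big].\label{eq:wick}
\end{align}
Put
\[
U_2=\sum_{p\in\mathcal P}\big(|\psi_p+\bar\psi_{-p}|^2-2c_p\big),\qquad U_3=4\re\int\wick{|\psi|^2\psi},\qquad U_4=\int\wick{|\psi|^4}.
\]
In Case I we set $Y=gnU_2$ and $Z=g\sqrt n\,U_3+gU_4$, so that $Y+Z=gU(\sqrt n+\psi)$. In Case II we set $Y=0$ and $Z=gU(\phi)$.

\begin{lemma}\label{lem:U}
Under $\mathbb P_\sigma$ we have $Y=\cO(1)$, $Z=\tO(\sqrt\eps)$ and $gU(\phi)=Y+Z+\cO(\eps)$.
\end{lemma}

\begin{proof}
The integral of a Wick monomial of degree $j$ is $\cO(\|\mathcal C\|_j^{j/2})$ under $\mathbb G_\sigma$, and it vanishes for $j=1$. By \eqref{eq:cov} and Lemma~\ref{lem:ideal},
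\[
U_2=\cO(T),\quad U_3=\cO(\ell^2T^{3/2}),\quad U_4=\tO(T^{9/4}),\quad z^2-n=R-\|\psi\|_2^2-n=\cO(T+\sqrt N),
\]
with $\tO$ in place of $\cO$ in Case II. This gives the bounds on $Y$ and $Z$. In Case I, \eqref{eq:wick} shows that
\[
U(\phi)-U(\sqrt n+\psi)=\cO(T^2+N)+(z-\sqrt n)U_3 .
\]
Since $|z-\sqrt n|\le|z^2-n|/\sqrt n=\cO(N^{1/3}\ell^{-2})$, the last claim follows.
\end{proof}

Let $\E_Y$ be the expectation in the probability measure proportional to $e^{-Y}\mathbb G_\sigma$.

\begin{lemma}\label{lem:gauss}
In Case I we have $\ln\E_{\mathbb G_\sigma}e^{-sY}\lesssim s^2$ for $s\geq0$, and
\begin{gather}
-\ln\E_{\mathbb G_\sigma}e^{-Y}=\mathcal B+O(\eps+\sigma\beta^2K^3),\qquad \E_YZ=O(\eps),\label{eq:g1}\\
\E_YZ^2=16g^2n\int\mathcal C^3+O(\eps+g^2\|\mathcal C\|_4^4).\label{eq:g2}
\end{gather}
These formulas remain valid for any smaller cutoff $K\ge\sqrt T$, with $n$ unchanged. For $\sigma=0$ and our choice of $K$, we have $\|\mathcal C\|_3^3\lesssim T^3\ell$ and
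\begin{equation}\label{eq:g3}
16g^2n\int\mathcal C^3=8a^2nT\ln T+O(\eps).
\end{equation}
\end{lemma}

\begin{proof}
Put $x_p=4gnc_p=16\pi an\,\beta c_p$. Integrating over each pair of modes $\{p,-p\}$ gives
\[
\ln\E e^{-sY}=\frac12\sum_{p\in\mathcal P}\big[sx_p-\ln(1+sx_p)\big].
\]
We have $|\beta c_p-p^{-2}|\le\beta$, and for $\sigma=0$ this difference is also at most $p^{-2}$. This proves the first two assertions.

Under $\E_Y$, the real and imaginary parts $\psi_r,\psi_i$ of $\psi$ are independent Gaussian fields. Their Fourier variances are $c_p/2-m_p'$ and $c_p/2$, where
\begin{equation}\label{eq:mp}
m'_p=\frac{c_px_p}{2(1+x_p)},\qquad\sum_{p\in\mathcal P}m_p'\lesssim T .
\end{equation}
Hence $\E_YU_4=3(\sum m'_p)^2\lesssim T^2$. By parity, $\E_YU_3=\E_YU_3U_4=0$. The Cauchy--Schwarz inequality gives $\E_YU_4^2\lesssim\|\mathcal C\|_4^4$.

Since $\int\psi=0$, we have $U_3=4\int\psi_r(\psi_r^2+\psi_i^2)$. Wick's rule gives
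\[
\E_YU_3^2=96\int\mathcal C_r^3+32\int\mathcal C_r\mathcal C_i^2,
\]
where the covariances satisfy $\mathcal C_i=\mathcal C/2$ and $\|\mathcal C_r-\mathcal C/2\|_\infty\lesssim T$. This equals $16\int\mathcal C^3+O(T^3)$, which proves \eqref{eq:g1} and \eqref{eq:g2}.

For $\sigma=0$, we expand $\bar n_p=\sum_{j\ge1}e^{-j\beta p^2}$ and use Poisson summation. Comparing the sum over $j$ with an integral, we find
\[
\mathcal C(x)=\sum_{j\ge1}(4\pi j\beta)^{-3/2}e^{-|x|^2/(4j\beta)}+O(T)=\frac T{4\pi|x|}+O(T+|x|^{-3}).
\]
We use this for $|x|\ge\eps$, and $|\mathcal C|\lesssim T^{3/2}$ elsewhere. Both $\int\mathcal C^3$ and $\int|\mathcal C|^3$ then equal $T^3\ln T/(32\pi^2)+O(T^3)$.
\end{proof}

\section{Proof of the upper bound}\label{sec:upper}

In this section $\sigma=0$, so $c+n=N$. We draw $\phi$ from $\mathbb P_0$ and put $\nu=|\phi|^2/R$. Given $\phi$, we draw $x_1,\dots,x_N$ independently with density $\nu$. By Lemma~\ref{lem:ideal}(d), their joint law is the position distribution of $\Gamma^<$. In Case II, all remainders in this section carry a further factor $\ell^C$, which we do not display.

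\subsection{The variational ansatz}

\begin{lemma}\label{lem:var}
Let $G\in H^1(\Lambda^N)$ be real and symmetric, with $\mathcal Z=\E G^2>0$. Then
\[
\beta(F-F_0)\le\mathcal Z^{-1}\E\big[\beta(|\nabla G|^2+VG^2)+G^2\ln G^2\big]-\ln\mathcal Z+O(N^{-\infty}).
\]
\end{lemma}

\begin{proof}
We may assume $\mathcal Z=1$. The trial state $G\Gamma^<G$ has the same nonzero eigenvalues as $\widehat\Gamma=(\Gamma^<)^{1/2}G^2(\Gamma^<)^{1/2}$. An integration by parts for each eigenfunction of $\Gamma^<$ gives
\[
\Tr H_NG\Gamma^<G=\Tr\Big(\sum_i-\Delta_i\Big)\widehat\Gamma+\E[|\nabla G|^2+VG^2].
\]
Hence
\[
\mathcal F(G\Gamma^<G)=F_0+TS(\widehat\Gamma,\Gamma^<)+\E[|\nabla G|^2+VG^2]+O(N^{-\infty}).
\]
For $\mathbf x=(x_1,\dots,x_N)$, let $P_{\mathbf x}$ project onto the function $(\Gamma^<)^{1/2}(\,\cdot\,,\mathbf x)$. Then $\Gamma^<=\E P_{\mathbf x}$ and $\widehat\Gamma=\E\,G^2P_{\mathbf x}$. Monotonicity of the relative entropy yields $S(\widehat\Gamma,\Gamma^<)\le\E\,G^2\ln G^2$ (compare \cite{HP}).
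\end{proof}

Let $f_0$ be the zero-energy scattering solution of $v_N$, normalized at infinity. It is radial and nondecreasing, and it equals $1-a/|x|$ for $|x|\ge R_0/N$. It also satisfies $f_0\ge1-a/|x|$ and $|\nabla f_0|\le a/|x|^2$, see \cite[Appendix~C]{LSSY}. We choose
\[
r=\sqrt{6\beta},\quad f=\min\{f_0/f_0(r),1\},\quad \eta=1-f^2,\quad\widetilde\eta=\min\{\eta,\sqrt\eps\},\quad \xi=2|\nabla f|^2+v_Nf^2 .
\]
Then $\int\xi=8\pi a/(1-a/r)$, $0\le\eta\le2a/|x|$, $|\nabla\eta|\lesssim a/|x|^2$ and $|\nabla\widetilde\eta|\lesssim N$. Direct integration gives
\begin{equation}\label{eq:eta}
\int\widetilde\eta=2g(1+O(\eps)),\quad\|\eta\|_1\lesssim g,\quad\|\eta\|_2\lesssim\frac{\sqrt\eps}N,\quad\|\nabla\eta\|_1\lesssim\frac\eps N,\quad\int(\eta-\widetilde\eta)\lesssim\frac{a^3}\eps.
\end{equation}
The first identity is the reason for the choice of $r$. For $N-3\le m\le N$, put
\[
J_m=\prod_{i<j\le m}f(x_i-x_j),\quad A_m=\sum_{i<j\le m}\widetilde\eta(x_i-x_j),\quad w_m(x)=\nu(x)\prod_{j\le m}f^2(x-x_j).
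\]
Note that $J_m^2\le e^{-A_m}$. Finally, let $\pi_m=(1-\|\eta\|_1)^m=1-O(\beta)$, and define $\mathcal W$ by
\[
gN^2\int\nu^2=\beta E_*+\mathcal W .
\]

\begin{lemma}\label{lem:fluct}
With $Z'=-2gcn(R-N)/N=\cO(\sqrt\eps)$, and with a deterministic constant $A_*$,
\begin{gather}
\mathcal W=Y+Z+Z'+\cO(\eps),\label{eq:W}\\
A_m=A_*+\mathcal W+\cO(\sqrt\eps),\label{eq:A}\\
\|w_m-\pi_m\nu\|_2=\cO(\sqrt{\eps/N}).\label{eq:w}
\end{gather}
\end{lemma}

\begin{proof}
We have $R-N=\cO(\sqrt N)$. The event $R<N/2$ has probability at most $e^{-N/C}$ and can be ignored. By the definition of $U$,
\[
\int|\phi|^4-R^2=c(N+n)+U+2c(R-N)-(R-N)^2 .
\]
We multiply by $gN^2/R^2=g(1-2(R-N)/N+\cO(1/N))$ and use Lemma~\ref{lem:U}. This gives \eqref{eq:W}.

Since $\psi(x)=\cO(T^{3/4})$, we have, uniformly in $x$,
\begin{equation}\label{eq:nu}
\nu(x)-1=\cO(T^{3/4}N^{-1/2}),\qquad\nu(x)=\cO(1).
\end{equation}
By H\"older's inequality, the same bounds hold at the random points $x+x_j$.

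For \eqref{eq:A}, we start with the conditional expectation. Let $\omega_k=1-\widehat{\widetilde\eta}(k)/\widehat{\widetilde\eta}(0)$. Then $\omega_0=0$, $|\omega_k|\le2$ and $|\omega_k-\omega_{k'}|\le r|k-k'|$. We have
\[
\E[A_m|\phi]=(1+\tau_m)\big(\beta E_*+\mathcal W-gN^2R^{-2}D\big),\qquad D=\sum_k\omega_k\big|\widehat{|\phi|^2}(k)\big|^2,
\]
with constants $\tau_m=O(\eps)$ that satisfy $\tau_m-\tau_N=O(1/N)$. Put $\Sigma_p=\sum_q\omega_{p-q}c_q$. Wick ordering, together with $z^2=R-\|\psi\|_2^2$, gives
\[
D=D_*+2\Sigma_0(R-N)+2\sum_p(\Sigma_p-\Sigma_0)(|\psi_p|^2-c_p)+z^2D_2+zD_3+D_4 .
\]
Here $D_*=O(Nc)$ is deterministic, and $D_j$ is the Wick-ordered part of degree $j$.

Since $\omega_k^2c_k\lesssim1$, the Gaussian variances of $D_2$, $D_3$ and $D_4$ are bounded by constants times
\[
\sum_k\omega_k^2c_k^2\lesssim c,\qquad\sum_{k,q}\omega_k^2c_kc_qc_{q+k}\lesssim c^2,\qquad\|\mathcal C\|_4^4\lesssim T^{9/2}.
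\]
Moreover $|\Sigma_0|\le2c$ and $|\Sigma_p-\Sigma_0|\le r|p|c$, so the sum over $p$ has variance $O(c^3)$. Thus $D-D_*=\cO(NT^{3/4})$. It follows that \eqref{eq:A} holds with $\E[A_m|\phi]$ in place of $A_m$.

Given $\phi$, we use the Hoeffding decomposition
\[
A_m-\E[A_m|\phi]=(m-1)\sum_ih_1(x_i)+\sum_{i<j}h_2(x_i,x_j),
\]
where $h_1$ is centered and $h_2$ is centered in each variable. The function $h_1$ is the centered version of $\widetilde\eta*(\nu-1)$, so $h_1(x_i)=\cO(gT^{3/4}N^{-1/2})$. For Hilbert-space valued martingale differences and $q\ge2$, Burkholder's inequality states that
\[
\Big\|\sum_j\delta_j\Big\|_{L^q}\le q\Big(\sum_j\|\delta_j\|_{L^q}^2\Big)^{1/2}.
\]
It shows that the first sum in the decomposition contributes $\cO(\sqrt\eps)$.

For the second sum we use \cite[Theorem~3.2]{GLZ} and decoupling. They bound its conditional $L^q$-norm by
\[
Cq^2\Big(N\|h_2\|_{L^2(\nu\otimes\nu)}+\sqrt N\sup_x\|h_2(x,\cdot)\|_{L^2(\nu)}+\|h_2\|_\infty\Big).
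\]
The bracket is at most a constant times $N\|\eta\|_2\|\nu\|_2+\sqrt N\|\eta\|_2\|\nu\|_\infty^{1/2}+\sqrt\eps$. As $\|\nu\|_\infty\lesssim\sqrt M\|\nu\|_2$, it is $\cO(\sqrt\eps)$. This proves \eqref{eq:A}.

For \eqref{eq:w}, we reveal $x_1,\dots,x_m$ one at a time. The martingale differences of $w_m$ are bounded pointwise by $\nu\,(\eta(\cdot-x_j)+\eta*\nu)$. The $L^2(\Lambda)$-norm of this function is $\cO(\|\eta\|_2)$. Burkholder's inequality therefore gives $\|w_m-\nu(1-\eta*\nu)^m\|_2=\cO(\sqrt{\eps/N})$. Finally, by \eqref{eq:eta} and \eqref{eq:nu},
\[
|(1-\eta*\nu)^m-\pi_m|\le N|\eta*(\nu-1)|=\cO(\sqrt{\eps/N}).\qedhere
\]
\end{proof}

Let $\chi:\mathbb R\to[0,1]$ be $1$-Lipschitz, equal to $0$ below $-3\ell$ and to $1$ above $-2\ell$. Our trial function is
\[
G=e^{A_*/2}\chi(A_N-A_*)\,J_N .
\]
Let $\Omega_m$ be the event
\[
Y\ge-\ell,\qquad|\mathcal W-Y|\le1,\qquad|A_m-A_*-Y|\le1,\qquad\|w_m-\pi_m\nu\|_2\le1/4 .
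\]
It depends only on $\phi,x_1,\dots,x_m$. By Lemmas~\ref{lem:U}, \ref{lem:gauss} and \ref{lem:fluct}, its complement has probability $O(N^{-\infty})$. On $\Omega_m$ we have $\chi=1$ and $G^2\le e^{A_*}J_m^2\le e^{1-Y}$. We also recall that $\E e^{-2Y}\lesssim1$.

\subsection{The energy}

We show that
\begin{equation}\label{eq:energy}
\beta\,\E[|\nabla G|^2+VG^2]\le\E[G^2(\beta E_*+\mathcal W)]+C\eps .
\end{equation}
Wherever $\chi\ne0$, the product $e^{A_*}J_N^2$ is $O(N^3)$, and this remains true after removing any two factors $f^2$. Also $\nu\le M$, and $\xi$ and $|\nabla\eta|$ are integrable. Hence the terms containing $\chi'$ are $O(N^{-\infty})$. For the same reason, at a cost $O(N^{-\infty})$, we may insert the indicator of $\Omega_{N-2}$ in the two-body terms and that of $\Omega_{N-3}$ in the three-body terms.

For the two-body terms, let $m=N-2$, $w=w_m$ and $\widehat w=w/\int w$. Conditionally on $\phi,x_1,\dots,x_m$, they contribute
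\[
\binom N2e^{A_*}J_m^2\iint\xi(x-y)w(x)w(y)\le\frac{4\pi aN^2}{1-a/r}\,e^{A_*}J_m^2\int w^2 .
\]
The conditional expectation of $G^2$ is
\[
e^{A_*}J_m^2\iint f^2(x-y)w(x)w(y)\ge e^{A_*}J_m^2\Big[\Big(\int w\Big)^2-\|\eta\|_1\int w^2\Big].
\]
On $\Omega_m$ we have $\int w\ge1/2$ and $\|\eta\|_1\int\widehat w^2\le4M\|\eta\|_1\le1/2$. The two-body terms are therefore at most
\[
\frac{4\pi aN^2}{1-a/r}\,\E\bigg[1_{\Omega_m}G^2\frac{\int\widehat w^2}{1-\|\eta\|_1\int\widehat w^2}\bigg].
\]
By \eqref{eq:w}, $\|\widehat w-\nu\|_2=\cO(\sqrt{\eps/N})$ on $\Omega_m$. Since $\int(\widehat w-\nu)=0$, \eqref{eq:nu} implies
\[
\int\widehat w^2-\int\nu^2=2\int(\nu-1)(\widehat w-\nu)+\|\widehat w-\nu\|_2^2=\cO(\sqrt T/N).
\]
As $a/r+\|\eta\|_1\lesssim\sqrt T/N$, the two-body terms give the right side of \eqref{eq:energy}.

For the three-body terms, let $m=N-3$ and $w=w_m$. Their conditional expectation is at most $N^3e^{1-Y}$ times
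\[
\Big|\iiint w(x)w(y)w(y')\,\nabla\eta(x-y)\cdot\nabla\eta(x-y')\,\big(1-\eta(y-y')\big)\Big| .
\]
The part containing $\eta(y-y')$ is $\lesssim a^3r\|\nu\|_3^3$. The other part equals $\int w|\nabla\eta*w|^2$. Since $\int\nabla\eta=0$, it is at most
\[
2\int\nu\,|\nabla\eta*(\nu-1)|^2+2M\|\nabla\eta\|_1^2\|w-\pi_m\nu\|_2^2=\cO(\sqrt T/N^3).
\]
This proves \eqref{eq:energy}.

\subsection{The entropy and the final upper bound}

Put $\widetilde A=A_N-A_*$ and $\Delta=\mathcal W-\widetilde A=\cO(\sqrt\eps)$. Since $G^2\ln G^2\le-\widetilde AG^2$, Lemma~\ref{lem:var} and \eqref{eq:energy} yield
\begin{equation}\label{eq:up1}
\beta(F-F_0-E_*)\le\mathcal Z^{-1}\big(\E[G^2\Delta]+C\eps\big)-\ln\mathcal Z+O(N^{-\infty}).
\end{equation}
The function $\zeta=1-(1-\eta)e^{\widetilde\eta}$ satisfies $0\le\zeta\le\eta-\widetilde\eta+\eta^2$, so $N^2\int\zeta\lesssim\eps$. On $\Omega_N$ we have $G^2=e^{-\mathcal W+\Delta}(1-\mathcal D)$ with $0\le\mathcal D\le\sum_{i<j}\zeta(x_i-x_j)$. In particular, $\E[\mathcal D|\phi]\lesssim\eps\int\nu^2$.

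Let $I=\E[1_{\Omega_N}e^{-\mathcal W}]\sim1$ and $I'=\E[1_{\Omega_N}e^{-\mathcal W}\Delta]=O(\sqrt\eps)$. Then
\[
\mathcal Z=I+I'+O(\eps),\qquad \E[G^2\Delta]=I'+O(\eps).
\]
The terms linear in $I'$ cancel in \eqref{eq:up1}, and its right side is $-\ln I+O(\eps)$.

In Case I, we insert \eqref{eq:W} and expand $e^{-(\mathcal W-Y)}$ to second order. By Lemma~\ref{lem:ideal}(d), we may then take $R$ and $\psi$ independent. With this law, $\E Z'$ and $\E Z'^2$ are $O(\eps)$. Lemma~\ref{lem:gauss} gives
\begin{equation}\label{eq:upper}
\beta(F-F_0-E_*)\le\mathcal B-4a^2nT\ln T+C\eps .
\end{equation}

In Case II we have $-\ln I=\E\mathcal W+O_\prec(\eps)$. Moreover,
\[
N(N-1)\,\E\int\nu^2=2N^2-N-\sum_p\Tr n_p^2\Gamma^<\le2N(N-1).
\]
Hence $\E\mathcal W\le gn^2\prec\eps$. This proves the upper bounds in Theorem~\ref{thm:F} for $T\ge\ell^{k_0}$.

\section{Proof of the lower bound}\label{sec:lower}

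From now on $\sigma=1$, and $\E$ refers to $\mathbb P_1$ unless indicated otherwise.

\subsection{Reduction to a contact interaction}

We split the annihilation operator as $a_x=b_x+d_x$, where $b_x=\sum_{|p|\le K}e^{ipx}a_p$. Let $\lambda\ge1$ be at most a fixed power of $\ell$, and define
\[
\mathcal G=\{\|\phi\|_6^2\le\lambda N\},\qquad B_y=\Op(\phi(y)^21_{\mathcal G}).
\]
Bernstein's inequality $\|\phi\|_\infty^2\lesssim K\|\phi\|_6^2$ and \eqref{eq:op} give
\begin{equation}\label{eq:B}
\|B_y\|\lesssim\lambda KN,\qquad\int B_y^*B_y\,dy\le\lambda^2N^2 .
\end{equation}

\begin{proposition}\label{prop:op}
On $\mathcal H_N$ we have
\begin{align*}
H_N\ge{}&\sum_pe(p)n_p+T\mathcal N_>+E_*+T\Op\big(gU-g1_{\mathcal G^c}\|\phi\|_4^4\big)\\
&-C\Big(\sqrt T+a^2K\int B_y^*B_y\,dy+a^2K^{-2}\mathcal E\Big),
\end{align*}
where $\mathcal E$ may be chosen as either of the operators
\[
\mathcal E_1=\lambda^2N^2\Op(\|\psi\|_6^2+M),\qquad\mathcal E_2=\int B_y^*(b_y^*b_y+M)B_y\,dy .
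\]
\end{proposition}

\begin{proof}
The scattering lengths of $\min\{v,j\}$ increase to $a_v$ as $j\to\infty$, and the constants below are uniform in $j$. We may therefore assume that $v$ is bounded. Put $\vartheta=v_Nf_0\ge0$, so that $\int\vartheta=8\pi a$ and $1-f_0=\vartheta*(8\pi|x|)^{-1}$.

Let $\Psi\in\mathcal H_N$ be smooth and normalized. The positivity of $\iint v_N(x-y)\|(a_xa_y-f_0(x-y)B_y)\Psi\|^2$ gives
\begin{equation}\label{eq:square}
\langle V\rangle\ge\re\iint\vartheta(x-y)\langle a_xa_y\Psi,B_y\Psi\rangle-\frac12\Big(\int\vartheta f_0\Big)\int\|B_y\Psi\|^2 .
\end{equation}
We insert $a_x=b_x+d_x$ in the first term and treat the three kinds of terms in turn.

\emph{Two low momenta.} For $|p|\le K$ we have $|\widehat\vartheta(p)-8\pi a|\lesssim aK^2/N^2$. The Cauchy--Schwarz inequality in momentum space shows that
\[
\int\|(\vartheta*b-8\pi a\,b)_y\,b_y\Psi\|^2\,dy\lesssim(aK^2/N^2)^2MN^2 .
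\]
By \eqref{eq:B}, these terms equal $8\pi a\re\int\langle b_y^2\Psi,B_y\Psi\rangle$, up to $O(\lambda aK^{7/2})=O(\sqrt T)$.

\emph{One high momentum.} These terms are averages of expressions
\[
8\pi a\int\langle d_{y+t}\Psi,b^*_{y+t'}B_y\Psi\rangle\,dy,\qquad|t|,|t'|\le R_0/N .
\]
We claim that each integral is $\lesssim\langle\mathcal N_>\rangle^{1/2}\langle\mathcal E\rangle^{1/2}$ in absolute value. For $\mathcal E_2$, this follows from $[b_y,b_y^*]=M$ and from $\|b_{y+t'}-b_y\|^2\le MK^2|t'|^2N\le M$, which holds on states with at most $N$ particles.

For $\mathcal E_1$, write $b^*=a_0^*+(b-a_0)^*$. In the term with $a_0^*$, only the Fourier modes $|p|>K$ of $\phi(y)^2$ survive the integration. There we may replace $\phi(y)^2$ by $(\phi(y)-\phi_0)^2$. After the Cauchy--Schwarz inequality, the commutation relations and \eqref{eq:op}, it remains to bound the symbol
\[
1_{\mathcal G}\big[(z^2+1)\|\psi\|_4^4+\|\psi\|_6^2\|\phi\|_6^4+M\|\phi\|_4^4\big].
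\]
This is $\lesssim\lambda^2N^2(\|\psi\|_6^2+M)$, as claimed. The terms with one high momentum are thus bounded below by $-\frac1{16}K^2\langle\mathcal N_>\rangle-Ca^2K^{-2}\langle\mathcal E\rangle$.

\emph{Two high momenta.} These terms equal $\re\sum_{|p|>K}\widehat\vartheta(p)\langle a_p\Psi,C_p\Psi\rangle$, with $C_p=\int e^{-ipy}d_y^*B_y\,dy$. We add the part $\sum_{|p|>K}\epsilon_p\langle n_p\rangle$ of the kinetic energy, where $\epsilon_p=(1-1/N)(p^2-K^2/2)$. Completing the square gives the lower bound $-\sum_{|p|>K}\widehat\vartheta(p)^2\|C_p\Psi\|^2/(4\epsilon_p)$.

For $|p|>K$,
\[
\frac1{p^2-K^2/2}\le\widehat{\mathcal Y}(p):=\frac1{p^2+K^2}+\frac{6K^2}{(p^2+K^2)^2}.
\]
The function $\mathcal Y$ is the periodization of $e^{-K|x|}(|x|^{-1}+3K)/(4\pi)$. It satisfies $0\le\mathcal Y\le(4\pi|x|)^{-1}+CK$. Hence $\mathsf k=\frac14(1-1/N)^{-1}\vartheta*\vartheta*\mathcal Y$ obeys
\[
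\|\mathsf k\|_1\lesssim a^2K^{-2},\qquad\mathsf k(0)\le\frac12\int\vartheta(1-f_0)+Ca^2K .
\]
Normal ordering in the high modes, followed by \eqref{eq:B}, gives
\begin{align*}
\sum_p\widehat{\mathsf k}(p)\|C_p\Psi\|^2&\le\mathsf k(0)\int\|B_y\Psi\|^2+\iint\mathsf k(y-y')\langle B_yd_{y'}\Psi,B_{y'}d_y\Psi\rangle\\
&\le\mathsf k(0)\int\|B_y\Psi\|^2+C\lambda^2\langle\mathcal N_>\rangle .
\end{align*}

We now collect the main terms. Since $\frac12\int\vartheta f_0+\frac12\int\vartheta(1-f_0)=4\pi a$, they add up to
\[
4\pi a\int\big(\|b_y^2\Psi\|^2-\|(b_y^2-B_y)\Psi\|^2\big)\ge\big\langle W-4\pi a\Op(1_{\mathcal G^c}\|\phi\|_4^4)\big\rangle,
\]
where $W=4\pi a\int b_y^{*2}b_y^2\,dy$. We have $b^{*2}b^2=b^2b^{*2}-4Mbb^*+2M^2$, $\Op(R)=N+M-\mathcal N_>$ and $c=N-n+M-1$. These identities give
\begin{equation}\label{eq:contact}
W=E_*+4\pi a\big[\Op(U)-2n-2-(4N-2n-4)\mathcal N_>\big].
\end{equation}
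After all multiples of $\mathcal N_>$ have been subtracted, the kinetic energy left in a mode $|p|>K$ is at least $p^2/N+K^2/4\ge e(p)+T$.
\end{proof}

\subsection{An a-priori bound}

\begin{lemma}\label{lem:apriori}
Let $s\ge2$ be at most a fixed power of $\ell$, let $\lambda=s\ell^6$, and put
\[
X=gU-g1_{\mathcal G^c}\|\phi\|_4^4-\lambda^2\beta^2\|\psi\|_6^2 .
\]
Then $\mathbb P_1(\mathcal G^c)\le e^{-N^{1/3}}$ and $\E e^{-sX}\le e^{\ell^C}$.
\end{lemma}

\begin{proof}
Let $\|h\|_*^2=\sum_{\mathcal P}|h_p|^2/c_p$. For $\int h=0$ we have $\|h\|_6\lesssim\|\nabla h\|_2\lesssim K\|h\|_*$. Gaussian concentration therefore gives
\[
\mathbb G_1\big(\|\psi\|_6>C\sqrt c+t\big)\le e^{-t^2/(CK^2)} .
\]
With Lemma~\ref{lem:ideal}(c) and $c+M\lesssim\ell^2N$, we obtain
\[
\mathbb P_1(\mathcal G^c)\le e^{-\lambda N/(CK^2)},\qquad\E\,e^{3s\lambda^2\beta^2\|\psi\|_6^2}\lesssim N,\qquad\E\,e^{3sg(4c+2n)R}\le e^{Cs\ell^4\beta N}.
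\]
On $\mathcal G^c$ we use $U-\|\phi\|_4^4\ge-(4c+2n)R$. As $\lambda/K^2\gg s\ell^4\beta$, H\"older's inequality shows that this set contributes at most $1$ to $\E e^{-sX}$. By H\"older's inequality again, it remains to prove
\[
\ln\E_{\mathbb G_1}e^{\Phi}\prec1,\qquad\text{where}\quad\Phi(\psi)=3s\sup_{z\in\mathbb C}\big(-gU(z+\psi)\big)_+ .
\]

The dual form of Talagrand's transport inequality \cite{Tal} states that, for bounded continuous $\Phi$,
\[
\ln\E_{\mathbb G_1}e^\Phi\le\E_{\mathbb G_1}\sup_{h_+}\big(\Phi(\psi+h_+)-\|h_+\|_*^2\big).
\]
Since $U\ge-2c(c+n)$, we have $0\le\Phi\prec\beta N$. Thus only $\|h_+\|_*^2\prec\beta N$ matters. Moreover $U(\phi)\ge0$ if $R\ge4c+2n$, so only $|z|^2\prec N$ matters. We may therefore assume that $h=z+h_+$ satisfies $\|h\|_6^2\prec N$.

We drop the first, nonnegative, term in \eqref{eq:wick}. The others have the form $\int P_j(h)\xi_j$, with $1\le j\le4$. Here $\xi_j$ is a Wick monomial of degree $j$ in $\psi$, and $P_j$ is a polynomial of degree $4-j$ in $h,\bar h,\sqrt n$. For $j\le3$, an integration by parts gives
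\[
\Big|\int P_j(h)\xi_j\Big|\le\|P_j(h)\|_1\Big|\int\xi_j\Big|+\|\nabla P_j(h)\|_{6/5}\,\|\nabla\Delta^{-1}\xi_j\|_6 .
\]
By H\"older's inequality,
\[
\|P_j(h)\|_1\prec N^{(4-j)/2},\qquad\|\nabla P_j(h)\|_{6/5}\prec N^{(3-j)/2}\sqrt T\,\|h_+\|_* .
\]
The Fourier coefficients of $\xi_j$ are uncorrelated and vanish for $|k|>jK$. Their variances are $c_k$ for $j=1$, and $\lesssim\|\mathcal C\|_j^j$ for $j\geq2$. Hence, by \eqref{eq:cov},
\[
\int\xi_j=\tO(TN^{(j-2)/2})\quad(j\le4),\qquad\|\nabla\Delta^{-1}\xi_j\|_6=\tO(\sqrt T\,N^{(j-1)/2})\quad(j\le3).
\]
It follows that $-gU(h+\psi)\le Q(\psi)(1+\|h_+\|_*)$, where $Q=\tO(1)$ does not depend on $h$. The supremum in Talagrand's inequality is then $\lesssim sQ+s^2Q^2$, whose expectation is $\prec1$.
\end{proof}

\subsection{Final lower bound}\label{sec:final}

We take $s=2$ in Lemma~\ref{lem:apriori} and $\mathcal E=\mathcal E_1$ in Proposition~\ref{prop:op}. For every state $\Gamma$ with Husimi measure $\mathbb Q$, we obtain
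\begin{equation}\label{eq:low1}
\beta(\mathcal F(\Gamma)-F_0-E_*)\ge S(\Gamma,\Gamma^e)+\E_{\mathbb Q}X+\Tr\mathcal N_>\Gamma-\ell^C\eps .
\end{equation}
Let $\mathbb P_X$ be the probability measure proportional to $e^{-X}\mathbb P_1$, and let $\E_X$ be its expectation. Monotonicity of the relative entropy gives
\begin{equation}\label{eq:low2}
S(\Gamma,\Gamma^e)+\E_{\mathbb Q}X\ge\Ent(\mathbb Q|\mathbb P_1)+\E_{\mathbb Q}X=\Ent(\mathbb Q|\mathbb P_X)-\ln\E e^{-X}.
\end{equation}

By Lemma~\ref{lem:U}, $X=Y+Z+\tO(\eps)$. For every $k$ we thus have $X-Y\prec\sqrt\eps$ outside an event of probability $e^{-\ell^k}$. We choose $k$ larger than the exponent in Lemma~\ref{lem:apriori}, so that this event is negligible by H\"older's inequality. Expanding the exponential, we find for every $\varphi=\tO(1)$ that
\begin{equation}\label{eq:expand}
\E[\varphi e^{-X}]=\E[\varphi e^{-Y}(1-Z)]+O_\prec(\eps).
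\end{equation}

Take $\varphi=1$. In Case I, we may replace the law of $\psi$ by $\mathbb G_1$ and use \eqref{eq:g1}. In Case II, \eqref{eq:contact} and Lemma~\ref{lem:ideal} give
\[
\E Z=\beta(\Tr W\Gamma^e-E_*)+O(\beta)=g\Big(n^2-\sum_p\Tr n_p^2\Gamma^<\Big)+O(\beta)\prec\eps .
\]
In both cases, $-\ln\E e^{-X}=\mathcal B+O_\prec(\eps)$. With \eqref{eq:low1} and \eqref{eq:low2}, this completes the proof of Theorem~\ref{thm:F}(a) for $T\ge\ell^{k_0}$. Comparison with the upper bound also yields
\begin{equation}\label{eq:stab}
\Ent(\mathbb Q|\mathbb P_X)+\Tr\mathcal N_>\Gamma\le\beta(\mathcal F(\Gamma)-F)+\ell^C\eps .
\end{equation}

\subsection{Uniformity in the temperature}\label{sec:uniform}

Put $T_1=\ell^{k_0}$. For $T\le2T_1$ we have $F_0\prec1$, $T\mathcal B\prec1$ and $N-N_0\le N_c\prec1$. The explicit terms in \eqref{eq:main} then equal $4\pi aN^2+O_\prec(1)$.

The free energy is nonincreasing and concave in $T$. For $T\le T_1$, this gives
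\[
F(T_1)\le F(T)\le2F(T_1)-F(2T_1).
\]
Hence $F(T)=4\pi aN^2+O_\prec(1)$, and Theorem~\ref{thm:F}(a) holds for all temperatures.

\subsection{The logarithmic term}

We now assume that $\delta_0T_c\le T\le(1-\delta_0)T_c$. Then Case I applies, with $n\sim N$ and $\eps\sim N^{-1/3}$. Since $\ln T=\frac23\ell+O(1)$, and in view of \eqref{eq:upper}, it remains to prove
\begin{equation}\label{eq:goal}
\beta(F-F_0-E_*)\ge\mathcal B-4a^2nT\ln T-C\eps\ell^{3/4}.
\end{equation}

Let $\Gamma$ be the Gibbs state, and keep $X$ as in Section~\ref{sec:final}. By \eqref{eq:stab}, $\Ent(\mathbb Q|\mathbb P_X)\le s\eps$, where $s$ is some power of $\ell$. We also have $S(\Gamma,\Gamma^e)\prec1$. Indeed, \eqref{eq:low1} gives $S(\Gamma,\Gamma^e)+\E_{\mathbb Q}X\le C$, while $S(\Gamma,\Gamma^e)+2\E_{\mathbb Q}X\ge-\ln\E e^{-2X}\ge-\ell^C$.

We apply Proposition~\ref{prop:op} a second time, now with $\lambda=4s\ell^6$ and $\mathcal E=\mathcal E_2$. With this new $\lambda$, put $X'=gU-g1_{\mathcal G^c}\|\phi\|_4^4$. Lemma~\ref{lem:apriori} shows that $\E e^{-4sX'}\le e^{\ell^C}$.

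\medskip
\emph{Step 1: The remainder in Proposition~\ref{prop:op}.} For $j=2,3$, let
\[
O_j=N^{-j}\int(b_y^{j-2}B_y)^*\,b_y^{j-2}B_y\,dy .
\]
By \eqref{eq:op}, $0\le O_j\le\lambda^j$. Since $b_y^{j-2}B_y=b_y^j-\Op(\phi(y)^j1_{\mathcal G^c})$, we also have $O_j\le\Op(\varphi_j)$, where
\[
\varphi_j=2N^{-j}\int\big(\wick{|\phi|^{2j}}_M+1_{\mathcal G^c}|\phi|^{2j}\big).
\]
Here $\wick{|\phi(y)|^{2j}}_M$ is the Wick power with constant $M$, which is the symbol of $b_y^{*j}b_y^j$.

We expand this Wick power in the Wick monomials of $\psi$. The coefficients are polynomials in $z=\sqrt n+\tO(T/\sqrt N)$ and in $c-M=O(N)$. The integral of a monomial of degree $i\ge1$ is $\tO(TN^{(i-2)/2})$. Hence $\varphi_j\le C+\tO(T/N)$. For a suitable constant $C_1$, it follows that $\E(\varphi_j-C_1)_+\le e^{-\ell^k}$ for every $k$.

Let $\Pi$ be the spectral projection of $\Op((\varphi_j-C_1)_+)$ onto $[1,\infty)$. Then $\Tr\Pi\Gamma^e\le e^{-\ell^k}$, and monotonicity of the relative entropy gives
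\[
\Tr\Pi\Gamma\le\ell^{-k}\big(S(\Gamma,\Gamma^e)+\ln2\big).
\]
Moreover,
\[
O_j\le2(1-\Pi)O_j(1-\Pi)+2\Pi O_j\Pi\le2(C_1+1)+2\lambda^j\Pi .
\]
Taking $k$ large, we get $\Tr O_j\Gamma\lesssim1$. The remainder in Proposition~\ref{prop:op} therefore has expectation $\lesssim K+(N+M)/K^2\lesssim K$. Thus
\begin{equation}\label{eq:step1}
\beta(F-F_0-E_*)\ge S(\Gamma,\Gamma^e)+\E_{\mathbb Q}X'-C\eps\ell^{2/3}.
\end{equation}

\emph{Step 2: Truncation.} Let $K_1=\sqrt T\ln\ell$. We split $\psi=\psi_1+\psi_2$, where $\psi_1$ contains the modes $|p|\le K_1$. Define $Y_1$, $Z_1$ and $\mathcal C_1$ like $Y$, $Z$ and $\mathcal C$, but with the cutoff $K_1$. Put
\[
\Delta=Y-Y_1+Z,\qquad\Delta'=\Delta\,1(|\Delta|\le\eps^{2/5}),\qquad Y'=\min\{Y_1,\ell^2\},\qquad\mathsf r=gU-Y-Z .
\]
The Gaussian variance of $Y-Y_1$ is $\lesssim\beta^2M$, so $\Delta=\tO(\sqrt\eps)$. The complement of the event
\[
\Omega=\mathcal G\cap\{|\Delta|\le\eps^{2/5}\}\cap\{|\mathsf r|\le\eps^{3/4}\}
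\]
thus has probability at most $e^{-\ell^k}$ for every $k$. With $X'_-$ denoting the negative part, we have pointwise
\[
X'\ge Y'+\Delta'-1_\Omega|\mathsf r|-1_{\Omega^c}(X'_-+2\ell^2).
\]

Lemma~\ref{lem:U} and \eqref{eq:expand} give $\E_X|\mathsf r|\lesssim\eps$. By Pinsker's inequality,
\[
\E_{\mathbb Q}1_\Omega|\mathsf r|\lesssim\eps+\eps^{3/4}\sqrt{s\eps}\lesssim\eps .
\]
For the last term we use the entropy inequality $\E_{\mathbb Q}\varphi\le\Ent(\mathbb Q|\mathbb P_X)+\ln\E_Xe^\varphi$, with $\varphi=s1_{\Omega^c}(X'_-+2\ell^2)$. H\"older's inequality and the bounds on $\E e^{-2X}$ and $\E e^{-4sX'}$ show that $\E_Xe^\varphi=1+O(N^{-\infty})$. Altogether,
\begin{equation}\label{eq:step2}
\E_{\mathbb Q}X'\ge\E_{\mathbb Q}(Y'+\Delta')-C\eps .
\end{equation}

\emph{Step 3: A partial measurement.} We apply the following channel to $\Gamma$ and to $\Gamma^e$. Measure the modes $|p|\le K_1$ with coherent states, and trace out the modes $|p|>K$. Rotate all remaining phases by $e^{-i\theta}$, where $\theta$ is the measured phase of $\phi_0$, and then discard $\phi_0$. The output consists of the classical variable $\psi_1$ and a quantum state of the modes $K_1<|p|\le K$. Let $\Op_2$ be the analogue of $\Op$ for these modes. The expectation of $\Op_2(\varphi(\psi_1,\cdot))$ in the output for $\Gamma$ equals $\E_{\mathbb Q}\varphi(\psi)$.

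By Lemma~\ref{lem:ideal}(c), the output for $\Gamma^e$ is at most $\Theta\,\mathbb G_1(d\psi_1)\otimes\rho$. Here $\rho$ is the ideal grand canonical state of the modes $K_1<|p|\le K$ at $\mu=0$. We use monotonicity of the relative entropy, operator monotonicity of the logarithm, and the Gibbs variational principle. They give
\begin{equation}\label{eq:step3}
S(\Gamma,\Gamma^e)+\E_{\mathbb Q}(Y'+\Delta')\ge-\ln\E_{\mathbb G_1}\Big[e^{-Y'}\Tr e^{\ln\rho-\Op_2(\Delta')}\Big]-\ln\Theta .
\end{equation}

For self-adjoint $A$ with $\|A\|\le1$, Duhamel's expansion and H\"older's inequality for traces yield
\[
\Tr e^{\ln\rho-A}=1-\Tr\rho A+\tfrac12\|A\|_\rho^2+O(\|A\|^3),\qquad\|A\|_\rho^2=\int_0^1\Tr\rho^{1-t}A^*\rho^tA\,dt .
\]
In our case $\|A\|^3\le\eps^{6/5}$. For real $\varphi$ we have $\|\Op_2(\varphi)\|_\rho^2\le\Tr\rho\Op_2(\varphi)^2\le\E_{\mathbb G_1}[\varphi^2|\psi_1]$. We can therefore remove the truncations in $Y'$ and $\Delta'$ from the expanded expression at a cost $O(N^{-\infty})$. Since $\E_{\mathbb G_1}[\Delta|\psi_1]=Z_1$, the expectation on the right side of \eqref{eq:step3} equals
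\begin{equation}\label{eq:step3b}
\E_{\mathbb G_1}\Big[e^{-Y_1}\Big(1-Z_1+\tfrac12Z_1^2+\tfrac12\|\Op_2(\Delta-Z_1)\|_\rho^2\Big)\Big]+O(\eps).
\end{equation}

\emph{Step 4: The remaining quantum modes.} Given $\psi_1$, we expand $\Delta-Z_1$ in nonconstant Wick monomials $\mathsf M$ in the Fourier coefficients of $\psi_2$. The operator $\Op_2(\mathsf M)$ is the corresponding Wick monomial relative to $\rho$. In the trace defining $\|\cdot\|_\rho$, the two possible contractions for a mode $p$ are $c_pe^{-t\beta p^2}$ and $c_pe^{-(1-t)\beta p^2}$. By Wick's theorem, different monomials are orthogonal, and
\[
\|\Op_2(\mathsf M)\|_\rho^2=\E_{\mathbb G_1}|\mathsf M|^2\int_0^1e^{-\beta(tE_++(1-t)E_-)}\,dt .
\]
Here $E_+$ and $E_-$ are the sums of $p^2$ over the conjugated and the unconjugated factors of $\mathsf M$.

If both kinds of factors occur, the integral is at most $e^{-(\ln\ell)^2}$. These monomials contribute at most $\ell^Ce^{-(\ln\ell)^2}\eps\le\eps$ to \eqref{eq:step3b}. With $h=\sqrt n+\psi_1$ and $c_1=\mathcal C_1(0)$, the other monomials add up to
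\[
2g\re\int\big[h^2\bar\psi_2^2+2(|h|^2-2c_1)h\bar\psi_2\big].
\]
For each of them the integral is at most $T/p^2\le1$, where $p$ is any of its momenta. As $c_p\le2$ for $|p|>K_1$, their total squared norm is at most a constant times
\[
g^2\Big(\sum_{p\in\mathcal P}\frac T{p^2}\,\|h\|_4^4+\|h\|_6^6+c_1^2\|h\|_2^2\Big)=\cO\big((\beta K+\beta^2N)(\ln\ell)^9\big)=\cO(\eps\ell^{3/4}).
\]
Here we used $c_1\lesssim N(\ln\ell)^3$.

Finally, we apply \eqref{eq:g1} and \eqref{eq:g2} with the cutoff $K_1$. Minus the logarithm of \eqref{eq:step3b} equals
\[
\mathcal B-8g^2n\int\mathcal C_1^3+O(\eps\ell^{3/4}).
\]
Let $\mathcal C_0$ be the covariance for $\sigma=0$ with cutoff $K$. The Hausdorff--Young inequality gives $\|\mathcal C_1-\mathcal C_0\|_3\lesssim K_1^2$. Together with $\|\mathcal C_0\|_3^3\lesssim T^3\ell$, this implies
\[
\Big|\int\mathcal C_1^3-\int\mathcal C_0^3\Big|\lesssim T^3\ell^{2/3}(\ln\ell)^2 .
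\]
Now \eqref{eq:goal} follows from \eqref{eq:g3} and \eqref{eq:step1}--\eqref{eq:step3}. This completes the proof of Theorem~\ref{thm:F}.

\section{Proof of the asymptotics of the one-particle density matrix}\label{sec:pdm}

Let $\Gamma$ be as in Theorem~\ref{thm:pdm}, and put $\mathcal S=\beta\delta'$. By \eqref{eq:stab}, both $\Ent(\mathbb Q|\mathbb P_X)$ and $\Tr\mathcal N_>\Gamma$ are $\prec\mathcal S$.

We first record a consequence. Suppose that $\varphi$ is real and $\E e^{|\varphi|}\le e^{\ell^C}$. Lemma~\ref{lem:apriori} and the Cauchy--Schwarz inequality give $\E_Xe^{|\varphi|/2}\le e^{\ell^C}$. By Jensen's inequality, $\E_X\exp(\ell^{-C}|\varphi|)\le2$ for a larger $C$. Hence $\ln\E_Xe^{t(\varphi-\E_X\varphi)}\prec t^2$ for $|t|$ below a negative power of $\ell$. We insert this into the entropy inequality and optimize in $t$, which gives
\begin{equation}\label{eq:transfer}
|\E_{\mathbb Q}\varphi-\E_X\varphi|\prec\sqrt{\mathcal S}+\mathcal S .
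\end{equation}

\subsection{The thermal cloud and the condensate}

Let $P_0$, $P_+$ and $P_>$ be the projections onto the modes $p=0$, $p\in\mathcal P$ and $|p|>K$. For self-adjoint $A=P_+AP_+$ with $\|A\|\le1$, we take
\[
\varphi=\beta\Big(\langle\psi,A\psi\rangle-\sum_{p\in\mathcal P}A_{pp}c_p\Big).
\]
Since $\beta c_p\le1/4$ and $\beta^2\sum c_p^2\lesssim1$, we have $\E_{\mathbb G_1}e^{|\varphi|}\lesssim1$. Thus \eqref{eq:transfer} applies.

By \eqref{eq:expand}, $\E_X\varphi$ equals $\E_Y\varphi$ in Case I and $\E\varphi$ in Case II, up to $O_\prec(\sqrt\eps)$. For $p,q\in\mathcal P$ we have
\[
\E_{\mathbb Q}\psi_p\bar\psi_q=\gamma(p,q)+\delta_{pq},\qquad\E_Y\psi_p\bar\psi_q=\delta_{pq}(c_p-m'_p),
\]
with $m'_p$ from \eqref{eq:mp}. In Case I, the bound $|\beta c_p-p^{-2}|\le\beta$ gives $\sum_{\mathcal P}|m_p-m'_p|\prec\sqrt T$. In Case II, $\sum m_p\prec\sqrt T$. Taking the supremum over $A$ and using Lemma~\ref{lem:ideal}, we find
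\begin{equation}\label{eq:pp}
\|P_+(\gamma-\gamma^{\rm B})P_+\|_{\rm tr}\prec T(\sqrt{\mathcal S}+\mathcal S)=\sqrt{T\delta'}+\delta' .
\end{equation}

The block $P_>\gamma P_>$ has trace $\prec\mathcal S$, and $\|P_>\gamma^{\rm B}P_>\|_{\rm tr}\lesssim\sqrt T$. Since $\gamma$ and $\gamma^{\rm B}$ have the same trace, the bound \eqref{eq:pp} also holds for $P_0(\gamma-\gamma^{\rm B})P_0$. A translation invariant state has no other blocks, so this proves the theorem for such states.

\subsection{The off-diagonal blocks}

For a general state we may assume $\delta'\le N$, since otherwise the claim is trivial. The right side of \eqref{eq:pp} is then $\lesssim\sqrt{N\delta'}$. Positivity of $\gamma$ gives $\|(1-P_>)\gamma P_>\|_{\rm tr}\prec\sqrt{N\mathcal S}$.

It remains to bound $\langle w|\gamma|0\rangle$ for unit vectors $w=P_+w$. If $\mathcal S\ge1$, then \eqref{eq:pp} implies $\langle w|\gamma|w\rangle\prec T\mathcal S$. Hence $\langle w|\gamma|0\rangle\prec\sqrt{NT\mathcal S}$.

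If $\mathcal S\le1$, we apply \eqref{eq:transfer} to $\varphi=(NT)^{-1/2}\re\,\bar\phi_0\langle w,\phi\rangle$. This is allowed because $2|\varphi|\le R/N+\beta|\langle w,\psi\rangle|^2$. The measure $\mathbb P_X$ is translation invariant, so $\E_X\varphi=0$. We again obtain $\langle w|\gamma|0\rangle\prec\sqrt{NT\mathcal S}=\sqrt{N\delta'}$.

\subsection{Uniformity in the temperature}\label{sec:pdmlow}

Let $T<T_1=\ell^{k_0}$. The value of $\mathcal F(\Gamma)$ does not increase when $T$ is raised to $T_1$. By Section~\ref{sec:uniform}, it then exceeds $F(T_1)$ by at most $\delta+\ell^C$. At both temperatures, $\|\gamma^{\rm B}-N|0\rangle\langle0|\,\|_{\rm tr}\prec1$. The result at $T_1$ therefore implies the result at $T$, and Theorem~\ref{thm:pdm} is proved.

\appendix
\section{Some properties of the ideal Bose gas}

We prove Lemma~\ref{lem:ideal}. Let $\mathsf Z_j$ be the partition function of $j$ free bosons in the modes $|p|\le K$. It is nondecreasing in $j$, because a particle can be added to the mode $p=0$. For both dispersion relations $p^2$ and $e(p)$, the sum $\omega$ of the Boltzmann weights over $|p|>K$ is $O(N^{-\infty})$. The sector $\mathcal N_>=j$ contributes at most $\omega^j\mathsf Z_N$ to the partition function. This proves (a), and it shows that $\mathcal N_>=j$ has probability at most $\omega^j$.

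Put $\Theta_0=\mathsf Z_N^{-1}e^{-\beta\mu N}\prod_{\mathcal P}(1+\bar n_p)$. In $\Gamma^e$ and in $\Gamma^<$, a configuration $(n_p)_{p\in\mathcal P}$ has probability at most
\[
(1-\omega)^{-1}\mathsf Z_N^{-1}e^{-\beta\sum p^2n_p}\,1\Big(\sum n_p\le N\Big).
\]
Since $\mu\le0$, this is at most $(1-\omega)^{-1}\Theta_0$ times its probability under the geometric law. Under that law,
\begin{equation}\label{eq:chernoff}
\E\exp\Big(\pm\beta\sum_{p\in\mathcal P}(n_p-\bar n_p)\Big)\lesssim1 .
\end{equation}
Indeed, $e^x(e^x-1)^{-2}\le x^{-2}$, so the second derivative of the logarithmic moment generating function is at most $T^2\sum_{p\ne0}(p^2-1)^{-2}$ on $[-\beta,\beta]$.

In Case I, $1/\Theta_0$ is the geometric probability of the event $\sum n_p\le N$. As $\beta n\gtrsim\ell^4$, \eqref{eq:chernoff} gives $\Theta_0=1+O(N^{-\infty})$ and $N_0=n+O(N^{-\infty})$.

In Case II, $N_c\ge N/2$, which implies $T\sim N^{2/3}$. The canonical free energy of the ideal gas exceeds the grand canonical one by at most $T(1+\ln(N+1))$, see \cite[Lemma~A.1]{DS}. Hence $\Theta_0\lesssim N$. From $N\le\bar n_0\sum_pe^{-\beta p^2}$ we get $e^{-\beta\mu}=1+1/\bar n_0\lesssim1$. We also have $\partial_\mu\bar n_p\le T/p^4$ and $|\mu|\le T/\bar n_0$, so that
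\[
\bar n_0\le N-N_c+CT^2/\bar n_0 .
\]
Thus $n=\bar n_0+O(N^{-\infty})\prec T$. In $\Gamma^<$, \eqref{eq:chernoff} now gives $n_0=\tO(T)$, while $n_p=\tO(1+\bar n_p)$ for $p\in\mathcal P$. This proves (b). We set $\Theta=\Theta_0e^{-\beta\mu}/(1-\omega)$.

In the Husimi measure of a state with definite occupation numbers, the $\phi_p$ are independent and have uniform phases, and $|\phi_p|^2$ is Gamma distributed with parameter $n_p+1$. A geometric mixture with mean $\bar n_p$ gives the circular Gaussian with variance $\bar n_p+1$. Given $\mathcal N_>$, the variable $R$ is Gamma distributed with parameter $N+M-\mathcal N_>$. This proves (c).

For (d), let $\mathbb P_0$ have the density
\[
\frac{e^{-\beta\mu N}}{\mathsf Z_N}\,\frac{R^N}{N!}\prod_{|p|\le K}e^{\beta(p^2-\mu)}\exp\big(-e^{\beta(p^2-\mu)}|\phi_p|^2\big)
\]
with respect to $d\phi$. The component of $\phi^{\otimes N}$ along a state with occupation numbers $(n_p)$ is $\sqrt{N!}\prod_p\phi_p^{n_p}/\sqrt{n_p!}$. Gaussian integration therefore gives $\E|u^{\otimes N}\rangle\langle u^{\otimes N}|=\Gamma^<$. We now write $e^{\beta(p^2-\mu)}=1+1/\bar n_p$ for $p\in\mathcal P$ and change variables from $|\phi_0|^2$ to $R$. The law of $(R,\psi)$ is then at most $\Theta_0e^{-\beta\mu}\frac{R^Ne^{-R}}{N!}dR\otimes\mathbb G_0$, as claimed.

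\end{document}
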